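\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Dc}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Global regularity via smooth Lie transport noise]{Global Regularity for the 3D Euler Equations via Smooth Lie Transport Noise}
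\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that circulation-preserving transport noise prevents blow-up of the incompressible Euler equations on $\R^3$ for all time. The noise consists of two time-independent, smooth, globally Lipschitz, divergence-free vector fields. The initial vorticity is compactly supported, of Gevrey order less than $3$, and of arbitrary size. Global regularity holds with probability close to one at large intensity, and with positive probability at every intensity. If the two fields may have nonzero divergence, the result extends to compactly supported H\"older vorticities, including those which blow up without noise.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study the Euler equations on $\R^3$ with Lie transport noise, in vorticity form:
\begin{equation}\label{Euler}
\begin{cases}
\dd\omega+\Lc_u\omega\dd t+\sqrt\nu\sum_{k=1}^2\Lc_{\sigma_k}\omega\circ\dd W^k=0,\\
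u=\Kc[\omega]:=\curl(-\Delta)^{-1}\omega,\\
\omega(0)=\omega_0,\quad \divg\omega_0=0.
\end{cases}
\end{equation}
Here $\Lc_v\omega=v\cdot\nabla\omega-\omega\cdot\nabla v+\omega\divg v$ is the Lie derivative of $\omega$ as a two-form. The Brownian motions $W^1,W^2$ are independent, $\nu>0$ is the intensity, and the integral is of Stratonovich type. For divergence-free $\sigma_k$ this is the model of Holm \cite{Hol15}. The noise both transports and stretches the vorticity, and Kelvin's circulation theorem holds along every path.

Our vector fields are explicit. Write $x'=(x_1,x_3)=|x'|(\cos\varphi,\sin\varphi)$ and $x^\perp=(-x_3,0,x_1)$. For a parameter $p>0$ let
\begin{equation}\label{xi}
\xi_1=p\cos(2\varphi)\,x-\sin(2\varphi)\,x^\perp,\qquad
\xi_2=p\sin(2\varphi)\,x+\cos(2\varphi)\,x^\perp .
\end{equation}
These fields are homogeneous of degree one, and they are divergence-free exactly when $p=\frac23$. To remove the singularity on the axis $x'=0$, set
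\[
\Cc=\{x:\ |x'|>1,\ |x_2|<|x'|\}.
\]
Fix a smooth $\phi$ which equals $1$ on $\Cc$, vanishes outside $\{|x'|>\frac12,\ |x_2|<2|x'|\}$, and satisfies $|\partial^\alpha\phi|\lesssim_\alpha(1+|x|)^{-|\alpha|}$. Define
\begin{equation}\label{sigma}
\sigma_k=\tfrac13\curl(\phi\,\xi_k\times x)\quad\text{if }p=\tfrac23,
\qquad \sigma_k=\phi\,\xi_k\quad\text{otherwise}.
\end{equation}
Then $\sigma_k=\xi_k$ on $\Cc$, all derivatives of $\sigma_k$ of positive order are bounded, and $\divg\sigma_k=0$ on $\R^3$ when $p=\frac23$.

\subsection{Background}
Without noise, classical solutions of the 3D Euler equations can break down. Elgindi \cite{Elg21} proved this for H\"older continuous vorticity, and Shkoller \cite{Shk26} obtained compactly supported examples for every H\"older exponent below $\frac13$. For recent constructions from smooth data see \cite{ABC26,Zhe26} and the references there. A central question in stochastic fluid dynamics is whether a physically meaningful noise can prevent such singularities.

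Positive results for transport noise have relied on the scaling limit of Galeati \cite{Gal20}, in which small-scale noise acts as an additional viscosity. Flandoli and Luo \cite{FL21} applied it to the Navier--Stokes equations with a noise that transports the vorticity without stretching it. Agresti \cite{Agr26} treated the Navier--Stokes equations with energy-preserving transport of the velocity. Holm's noise is harder, because it preserves neither energy nor enstrophy. Agresti, Butori and Luongo \cite{ABL26} proved that it gives global regularity with high probability if the dissipation is slightly stronger than the Laplacian.

Much less is known without viscosity. Blow-up can be prevented by linear It\^o noise, which acts as a damping \cite{GV14}, or by noise growing superlinearly in a norm of the solution \cite{BMX25}. Jiao and Romito \cite{JR26}, whose paper is our starting point, delayed blow-up for the Euler equations on $\mathbb T^3$ up to any prescribed finite time. They use a nonlocal pseudo-transport noise, designed to preserve an $H^r$ norm with $r>\frac52$. For Holm's Euler model there is a local theory with a Beale--Kato--Majda criterion \cite{CFH19,FL19}. We know of no result in the literature giving global classical solutions of this model for a general class of data.

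\subsection{Main results}
In the following statements the fields \eqref{sigma} are translated, so that their axis is far from the initial vorticity. The translation depends only on $\mathcal B$ and $\epsilon$.

\begin{theorem}[Informal version of Theorem \ref{main}]\label{inf1}
Let $p=\frac23$, so that the noise is divergence-free. Let $\mathcal B$ be a bounded set of vorticities of Gevrey order $q<3$ supported in a common ball, and let $\epsilon\in(0,1)$. If $\nu$ is large, then with probability at least $1-\epsilon$ the solutions of \eqref{Euler} are smooth for all $t\in[0,\infty)$, simultaneously for all $\omega_0\in\mathcal B$. For every $\nu>0$ this holds with positive probability.
\end{theorem}

\begin{theorem}[Informal version of Theorem \ref{holder}]\label{inf2}
Let $p=4$ and $\gamma\in(0,1)$. For every bounded set $\mathcal B$ of $C^\gamma$ vorticities supported in a common ball, the solutions are global in $C^\gamma$, with the same probabilities as in Theorem \ref{inf1}.
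\end{theorem}

Theorem \ref{inf1} is the main result, since it concerns Holm's model itself. Theorem \ref{inf2} is easier and uses a noise that does not preserve volume. It does preserve circulation, and it applies to the blow-up data of \cite{Shk26,Zhe26}.

The proofs use no scaling limit and no effective dissipation. We first describe the mechanism heuristically. The fields \eqref{xi} generate a nonlinear action of $SL_2(\R)$. For $p=\frac23$, their flow turns a ball into a flat layer of diameter $a$ and thickness $a^{-2}$, where $a\approx e^{2\nu t/3}$. The vorticity grows like $a$, so standard energy estimates are of no use. The velocity, however, has size $a^{-1}$, and the layer deforms itself only at the integrable rate $a^{-2}$. The remaining danger is the Kelvin--Helmholtz instability. A disturbance with $k$ oscillations along the layer grows at rate at most $\min\{ka^{-2},a\}$, and
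\begin{equation}\label{heur}
\int_0^\infty\min\{ka^{-2},a\}\dd t\lesssim\nu^{-1}k^{1/3}.
\end{equation}
Gevrey regularity of order less than $3$ pays for this loss.

There are two obstacles to this programme.
\begin{enumerate}
\item The noise must expand two directions. At each fixed time, a driftless Stratonovich flow has the same law as its inverse. For a volume-preserving flow which is linear, or ergodic on a compact manifold, the middle Lyapunov exponent therefore vanishes. Our nonlinear flow avoids this symmetry by carrying the vorticity to infinity.
\item The layer bends by much more than its thickness. Thus the solution is not a small perturbation of the vorticity transported by the noise alone. We follow the bending with a band-limited height function, and prove estimates for the Biot--Savart law that lose only a logarithm of the thickness.
\end{enumerate}

The stabilizing effect of stretching on a vortex sheet is classical at the linear level \cite{MG74}. Expansion is also a known source of global existence for compressible flows, see for example \cite{SS19}. Thin vortex layers were studied for analytic data and short times in \cite{BP92,CLS20}, and in three dimensions in \cite{EFM26}. We use the Gevrey energy method with decreasing radius as in \cite{LO97}.

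The whole space and the linear growth of the $\sigma_k$ are essential to our argument. We do not claim that the order $3$ is optimal, or that global regularity holds almost surely.

\subsection{Organization and notation}
Section \ref{sec-flow} describes the flow of the noise. Theorems \ref{inf1} and \ref{inf2} are proved in Sections \ref{sec-main} and \ref{sec-holder}. The appendices contain a commutator estimate and the local theory.

We write $y_h=(y_1,y_2)$, $\br k=1+|k|$, $Q_r=[-r,r]^3$ and $T_\delta y=(y_h,\delta y_3)$. A diffeomorphism $\Phi$ pushes forward vorticities and pulls back velocities by
\[
(\Phi_*\omega)\circ\Phi=\frac{D\Phi\,\omega}{\det D\Phi},\qquad \Phi^*u=(D\Phi)^{-1}\,u\circ\Phi .
\]
We say that $\zeta$ is \emph{transported by} $v$ if $\partial_t\zeta+\Lc_v\zeta=0$. If $\Phi$ is a rotation followed by a dilation of ratio $a$, then
\begin{equation}\label{scaling}
\Phi^*\Kc[\Phi_*\omega]=a^{-2}\Kc[\omega].
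\end{equation}

\section{The flow of the noise}\label{sec-flow}

For $G\in SL_2(\R)$ and $x'\neq0$, put $c=|Gx'|/|x'|$ and define $X_G(x)\in\R^3$ by
\[
X_G(x)'=c^{p-1}Gx',\qquad X_G(x)_2=c^px_2 .
\]
Since $c$ is a cocycle, this is an action of $SL_2(\R)$ on $\{x'\ne0\}$. It commutes with dilations and has Jacobian $c^{3p-2}$. The matrices
$S_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$S_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$
generate the fields $\xi_1$ and $\xi_2$. Hence the flow of $\sqrt\nu\sum_k\xi_k\circ\dd W^k$ is $X_{G_t}$, where
\[
\dd G_t=\sqrt\nu\sum_kS_kG_t\circ\dd W^k,\qquad G_0=I .
\]

\begin{definition}
Let $\gamma\in(0,1)$. A solution of \eqref{Euler} up to a stopping time $T_*$ is an adapted divergence-free field $\omega$, continuous on $[0,T_*)\times\R^3$, which satisfies \eqref{Euler} when tested against smooth fields. We require that $\|\omega_t\|_{C^\gamma}$ and $\supp\omega_t$ be almost surely bounded on compact subintervals of $[0,T_*)$.
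\end{definition}

The following facts are standard, see Appendix \ref{app-local}.

\begin{proposition}\label{local}
For every divergence-free $\omega_0\in C_c^\gamma$ there is a unique maximal solution $(\omega,T_*)$. Outside a null set independent of $\omega_0$, it has the following properties.
\begin{enumerate}
\item If $T_*<\infty$, then $\|\omega_t\|_{C^\gamma}$ or $\supp\omega_t$ is unbounded on $[0,T_*)$.
\item $\omega_t=(\Phi_t)_*\omega_0$ for a continuous family of $C^1$ diffeomorphisms. If $\omega_0$ is smooth, all spatial derivatives of $\omega$ are locally bounded on $[0,T_*)\times\R^3$.
\item As long as $\supp\omega_t\subset\Cc$, the field $(X_{G_t}^{-1})_*\omega_t$ is transported by $X_{G_t}^*u_t$.
\end{enumerate}
\end{proposition}

We use the Iwasawa decomposition $G_t=\mathsf R(\varphi_t)\mathsf A(c_t)\mathsf N(n_t)$. Here $\mathsf R(\varphi)$ is the rotation by $\varphi$,
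$\mathsf A(c)=\left(\begin{smallmatrix}c&0\\0&1/c\end{smallmatrix}\right)$ and
$\mathsf N(n)=\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$.
The map $O_t=X_{\mathsf R(\varphi_t)}$ is a rotation about the $x_2$-axis, so it preserves $\Cc$.

The other two factors are simple in a suitable chart. On $\{x_1>0\}$ let
\[
\Psi(x)=(\varrho^{p-1}x_1,\varrho^px_2,\varrho^{p-1}x_3),\qquad\varrho=|x'|/x_1 .
\]
This is an analytic diffeomorphism of the half-space, homogeneous of degree one, with Jacobian $\varrho^{3p-2}$. Also $\Psi(e_1)=e_1$ and $D\Psi(e_1)=I$. Direct substitution gives
\begin{equation}\label{chart}
X_{\mathsf A(c)}\circ\Psi=c^p\,\Psi\circ T_{c^{-2}},\qquad X_{\mathsf N(n)}\circ\Psi=\Psi\circ Y_n .
\end{equation}
The second identity holds where $r=1+nx_3/x_1>0$, with $Y_n(x)=(r^px_1,r^px_2,r^{p-1}x_3)$. The local flow $Y_n$ is generated by
\begin{equation}\label{b}
b(x)=\frac{x_3}{x_1}\big(px_1,\,px_2,\,(p-1)x_3\big).
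\end{equation}

\begin{lemma}\label{iwasawa}
There are independent standard Brownian motions $B^1,B^2$ such that
\[
\log c_t=\sqrt\nu B^1_t+\nu t,\qquad n_t=2\sqrt\nu\int_0^tc_r^{-2}\dd B^2_r .
\]
\end{lemma}

\begin{proof}
Conjugating $\circ\dd G\,G^{-1}$ by $\mathsf R(\varphi)$ gives
\[
\begin{pmatrix}\dd\log c&c^2\circ\dd n-\dd\varphi\\ \dd\varphi&-\dd\log c\end{pmatrix}
=\sqrt\nu\begin{pmatrix}\dd\tilde B^1&\dd\tilde B^2\\ \dd\tilde B^2&-\dd\tilde B^1\end{pmatrix},
\]
where
\begin{align*}
\dd\tilde B^1&=\cos2\varphi\circ\dd W^1+\sin2\varphi\circ\dd W^2,\\
\dd\tilde B^2&=-\sin2\varphi\circ\dd W^1+\cos2\varphi\circ\dd W^2 .
\end{align*}
The corresponding It\^o integrals $B^1,B^2$ are independent Brownian motions by L\'evy's theorem. From $\dd\varphi=\sqrt\nu\dd\tilde B^2$ we get $\tilde B^1_t=B^1_t+\sqrt\nu\,t$ and $\tilde B^2=B^2$. Finally, $c$ and $B^2$ have zero covariation.
\end{proof}

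The next lemma contains all the probability that we need. To treat all intensities together, we introduce for $\eta>0$ the clock
\begin{equation}\label{clock}
\Theta(t)=\int_0^t\min\{\eta e^{\kappa r},\nu^{-1}\}\dd r .
\end{equation}

\begin{lemma}\label{paths}
Fix $\kappa\in(0,\frac1{12}]$ and $\epsilon\in(0,1)$. There is $K\ge1$, independent of $\nu$ and $\eta$, with the following property. Let $\Omega_{\nu,\eta}$ be the event that, for all $0\le t\le t'\le t+1$,
\begin{gather}
K^{-1}e^{-(2+\kappa)t}\le c_{\Theta(t)}^{-2}\le Ke^{-(2-\kappa)t},\label{G1}\\
|n_{\Theta(t')}-n_{\Theta(t)}|\le Ke^{-(2-2\kappa)t}(t'-t)^{1/3}.\label{G2}
\end{gather}
Then $\Pb(\Omega_{\nu,\eta})>0$ for all $\nu,\eta>0$, and $\Pb(\Omega_{\nu,\eta})\ge1-\epsilon$ if $\nu\ge1/\eta$.
\end{lemma}

\begin{proof}
We have $\log c_{\Theta(t)}=B_{\nu\Theta(t)}+\nu\Theta(t)$ for a standard Brownian motion $B$. Choose $K_1$ such that
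\begin{equation}\label{LLN}
\Pb\big(2|B_r|\le\log K_1+\kappa r\text{ for all }r\ge0\big)\ge1-\epsilon/2 .
\end{equation}
If $\nu\ge1/\eta$, then $\nu\Theta(t)=t$, and \eqref{G1} holds on this event.

In general, $\nu\Theta'=1$ after some time $t_1$. Wiener measure has full support, so with positive probability $|\log c_{\Theta(t)}-t|\le1$ on $[0,t_1]$. Applying \eqref{LLN} to the later increments, we obtain \eqref{G1} with constant $e^2K_1$ with positive probability.

Now condition on a path of $B^1$ satisfying this bound. Since $\nu\Theta'\le1$, the process $n_{\Theta(\cdot)}$ is centered Gaussian, and its increments on $[j,j+2]$ have variance at most $CK_1^2e^{-2(2-\kappa)j}|t'-t|$. By Kolmogorov's criterion, its $C^{1/3}$ seminorm there has mean at most $CK_1e^{-(2-\kappa)j}$. Multiply by $e^{(2-2\kappa)j}$, sum over $j\ge0$, and use Markov's inequality. For $K$ large this gives \eqref{G2} with conditional probability at least $1-\epsilon/2$.
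\end{proof}

In the proofs of the two theorems we fix a path in $\Omega_{\nu,\eta}$ and use the clock \eqref{clock}. Thus $c_t,n_t,\omega_t$ will stand for $c_{\Theta(t)},n_{\Theta(t)},\omega_{\Theta(t)}$, and likewise for the other processes and for $T_*$. The only effect is that the velocity in Proposition \ref{local}(3) is multiplied by $\Theta'(t)\le\eta e^{\kappa t}$.

\section{Global regularity with divergence-free noise}\label{sec-main}

Throughout this section $p=\frac23$. Let $\mathcal G^q_R$ be the set of divergence-free fields $\omega_0$ supported in $B(0,R)$ such that $\|\partial^\alpha\omega_0\|_{L^\infty}\le R^{|\alpha|+1}(\alpha!)^q$ for all $\alpha$.

\begin{theorem}\label{main}
Let $1<q<3$, $R\ge1$ and $0<\epsilon<1$. There exist $\ell,\nu_0>0$ such that the following holds for \eqref{Euler} with the fields $\sigma_k(\cdot+\ell e_1)$. For every $\nu>0$ there is an event $\Omega_\nu$, with
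\[
\Pb(\Omega_\nu)>0,\qquad \Pb(\Omega_\nu)\ge1-\epsilon\quad\text{if }\nu\ge\nu_0,
\]
on which the solution from every $\omega_0\in\mathcal G_R^q$ is global and smooth in space. Moreover, on $\Omega_\nu$,
\begin{equation}\label{rates}
\limsup_{t\to\infty}\frac{\log\|u_t\|_{L^\infty}}t\le-\frac{2\nu}3,\qquad
\limsup_{t\to\infty}\frac{\log\|\omega_t\|_{L^\infty}}t\le\frac{2\nu}3 .
\end{equation}
\end{theorem}

We translate the data instead of the noise, so that $\supp\omega_0\subset B(\ell e_1,R)$. Fix
\[
\tfrac13<s<\tfrac1q,\qquad \kappa=\tfrac18\big(s-\tfrac13\big)<\tfrac1{12}.
\]
The other constants are chosen in the following order. First come $\iota\in(0,1)$ and $L\ge10$ from Lemma \ref{BS}, which depend only on $q$ and $s$. Next comes $K$ from Lemma \ref{paths}, then a small $\delta_0\le\iota/(4K)$, and finally a small $\eta$. We put
\[
\lambda=2R/\delta_0,\qquad \ell=\lambda L,\qquad\nu_0=1/\eta,\qquad\Omega_\nu=\Omega_{\nu,\eta}\ \text{(up to a null set)}.
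\]
For $2\le j\le6$ fix cut-offs $\chi_j(y)=\prod_{i=1}^3\tilde\chi_j(y_i)$, where $\tilde\chi_j=1$ on $[-j,j]$ and $\supp\tilde\chi_j\subset(-j-1,j+1)$. Fix also $\psi$ supported in $[-1,1]$ with $\int\psi=1$. All these functions are taken of Gevrey order $q$.

\subsection{Coordinates adapted to the layer}
We first replace the shear parameter $n$ by a Lipschitz function. On $[j,j+1]$ let $\hat n$ interpolate $n$ linearly on the grid of mesh $1/J_j$, where $J_j=\lceil(9K^2/\iota)^3e^{9\kappa j}\rceil$. Define
\begin{gather*}
m_t=c_t^2(n_t-\hat n_t),\qquad \beta_t=\delta_0\hat n_t',\qquad \delta_t=\delta_0c_t^{-2},\\
a_t=\lambda c_t^{2/3},\qquad \tau_t=\Theta'(t)a_t^{-2},\qquad M_t=K\delta_0^{-1}e^{(2+\kappa)t}.
\end{gather*}
By \eqref{G1} and \eqref{G2}, we have $a_t\ge1$ and
\begin{equation}\label{params}
|m_t|\le\iota,\qquad|\beta_t|\lesssim_{K,\iota}\delta_0e^{-(2-8\kappa)t},\qquad
M_t^{-1}\le\delta_t\le K\delta_0e^{-(2-\kappa)t}.
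\end{equation}
Since $G_t\mathsf N(-\hat n_t)=\mathsf R(\varphi_t)\mathsf N(m_t)\mathsf A(c_t)$, the identities \eqref{chart} give
\begin{equation}\label{Xi}
\Xi_t:=\lambda X_{G_t\mathsf N(-\hat n_t)}\circ\Psi\circ T_{\delta_0}
=a_tO_t\circ F_{m_t}\circ T_{\delta_t},\qquad F_m:=\Psi\circ Y_m .
\end{equation}
The map $F_m$ preserves volume, is homogeneous of degree one, and fixes $e_1$. It is analytic in $(m,x)$ near $(0,e_1)$, and $DF_0(e_1)=I$. Consequently
\begin{equation}\label{f}
f(x):=F_m(Le_1+x)-Le_1-x=O\big(|m||x|+|x|^2/L\big).
\end{equation}
Thus, for $\iota$ small and $L$ large, $f$ is holomorphic and as small as we wish on any given polydisc in $\mathbb C^3$.

By Proposition \ref{local}(3), \eqref{chart} and $T_{\delta_0}^*b=\delta_0b$, the field $(\Xi_t^{-1})_*\omega_t$ is transported by $\Theta'\Xi_t^*u+\beta b$. To follow the bending of the layer, we introduce a height function $h(t,y_h)$ and set
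\begin{gather*}
P_t(y)=Le_1+y+h(t,y_h)e_3,\qquad\zeta=\big((\Xi_t\circ P_t)^{-1}\big)_*\omega,\\
U=P_t^*\big(\Theta'\Xi_t^*u+\beta b\big).
\end{gather*}
While $\delta\|h\|_{L^\infty}<1$, the field $U$ is smooth and divergence-free on $Q_5$. Under the same condition, \eqref{f} gives
\begin{equation}\label{incone}
\Xi_t\circ P_t(Q_2)\subset a_tO_t(Le_1+Q_4)\subset\Cc .
\end{equation}
Let $\Pi_M$ be the Fourier projection onto $\{\br{k_h}\le M\}$. We define $h$ by
\begin{equation}\label{h-eq}
\partial_th=H:=\Pi_{M_t}\int_\R\psi(y_3)\,\chi_3U_3\dd y_3,\qquad h(0)=0 .
\end{equation}
Given the smooth solution $\omega$ and a finite horizon $T$, this is an ordinary differential equation in $\Pi_{M_T}L^2(\R^2)$, locally Lipschitz in $h$. Since $M_t$ increases, $h(t)=\Pi_{M_t}h(t)$. As long as $\supp\zeta\subset Q_2$, we have
\begin{equation}\label{zeta-eq}
\partial_t\zeta+v\cdot\nabla\zeta-\zeta\cdot\nabla v=0,\qquad v:=\chi_2\,(U-He_3).
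\end{equation}
At time zero, $\Xi_0^{-1}(x)=T_{\delta_0}^{-1}\Psi^{-1}(x/\lambda)$. As $\Psi^{-1}$ is $2$-Lipschitz on $B(Le_1,\delta_0/2)$, we get $\supp\zeta_0\subset Q_1$.

\subsection{Weighted norms}
Let $1\le M\le M_\infty<\infty$ and $0\le\rho\le1$. Put
\[
\mu(k)=\min\{\br k,M\},\qquad\Lambda(k)=\min\{\br k,M_\infty\}^s .
\]
Then $\Lambda$ is subadditive, and
\begin{equation}\label{mu}
\mu\le M^{1-s}\Lambda .
\end{equation}
This inequality is the rigorous counterpart of \eqref{heur}. The truncation at $M_\infty$ only serves to make our norms finite for smooth functions. In this subsection and the next, implicit constants depend only on $q$, $s$ and the cut-offs.

Call $w(k)=e^{\rho\Lambda(k)}g(|k|)$ \emph{admissible} if $g$ is locally Lipschitz, $1\le g(0)\le2$, and $6\le(1+r)g'(r)/g(r)\le10$ almost everywhere. Such a weight increases with $|k|$. Considering the larger of $|k|$ and $|l|$, we see that
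\begin{equation}\label{weight}
w(k+l)\lesssim w(k)w(l)\big(\br k^{-6}+\br l^{-6}\big).
\end{equation}
For a function $F$ on $\R^3$ let
\[
[F]_w(k_3)=\|w\hat F(\cdot,k_3)\|_{L^2(\R^2)} .
\]
We denote by $\|F\|_w$, $\|F\|_{w,1}$ and $\|F\|_{w,1+2}$ the norms of $[F]_w$ in $L^2(\R)$, $L^1(\R)$ and $L^1(\R)+L^2(\R)$. For $h=h(y_h)$ we put $\|h\|_w=\|w(\cdot,0)\hat h\|_{L^2(\R^2)}$. By \eqref{weight} and Young's inequality in $k_h$,
\begin{equation}\label{product}
[F_1F_2]_w\lesssim[F_1]_w*[F_2]_w,\qquad[hF]_w\lesssim\|h\|_w[F]_w .
\end{equation}
In particular $\|\cdot\|_{w,1}$ is an algebra norm, up to a constant, and this algebra acts boundedly on the other two spaces.

If $\chi$ is compactly supported and of Gevrey order $q$, then $|\hat\chi(k)|\le C\exp(-|k|^{1/q}/C)$. Since $s<1/q$, it follows that, for $0<\delta\le1$,
\begin{equation}\label{cutoff}
\|\chi\circ T_\delta\|_{w,1}\lesssim_\chi1,\qquad
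\|\chi F\|_w\lesssim_\chi\|F\|_{w,1+2},\qquad
\sup_{k_3}\,[\chi F]_w\lesssim_\chi\|F\|_w .
\end{equation}

The vertical components carry weaker weights. With $\mu_1=\mu_2=1$, $\mu_3=\mu$ and $w^+=w\br k/\mu$, set
\[
\|\zeta\|_{Z(w)}^2=\sum_{i=1}^3\|\zeta_i\|_{w/\mu_i}^2,\qquad
\|v\|_{V(w)}=\sum_{i=1}^3\|v_i\|_{w^+/\mu_i}.
\]
We shall use the weights
\[
w_0=e^{\rho\Lambda}\br k^8,\qquad w_*=\Lambda^{1/2}w_0,\qquad w_\theta=w_0+\theta w_*\quad(0\le\theta\le1).
\]
For $w=w_\theta$, all the weights $w/\mu_i$ and $w^+/\mu_i$ are admissible. The following commutator estimate is proved in Appendix \ref{app-comm}.

\begin{lemma}\label{comm}
For $v,\zeta\in C_c^\infty(\R^3;\R^3)$,
\begin{multline*}
\big|\br{v\cdot\nabla\zeta-\zeta\cdot\nabla v,\zeta}_{Z(w_0)}\big|\\
\lesssim M^{1-s}\Big(\|v\|_{V(w_0)}\|\zeta\|_{Z(w_*)}+\|v\|_{V(w_*)}\|\zeta\|_{Z(w_0)}\Big)\|\zeta\|_{Z(w_*)} .
\end{multline*}
\end{lemma}

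\subsection{Velocity estimates in a thin layer}
In this subsection time is fixed and $w=w_\theta$. We assume that $\zeta$ is smooth, divergence-free and supported in $Q_2$, and that
\begin{equation}\label{hyp}
M^{-1}\le\delta\le1,\qquad|m|\le\iota,\qquad h=\Pi_Mh,\qquad\delta\big(\|h\|_w+\|\nabla h\|_w\big)\le\iota .
\end{equation}
Let $\mathsf F=F_m\circ T_\delta\circ P$, $u^\sharp=\Kc[\mathsf F_*\zeta]$ and $U^\sharp=\mathsf F^*u^\sharp$. By \eqref{scaling} and \eqref{Xi},
\begin{equation}\label{U}
U=\tau U^\sharp+\beta P^*b\quad\text{on }Q_5 .
\end{equation}

\begin{lemma}\label{BS}
There are $\iota$ and $L$, depending only on $q$ and $s$, such that \eqref{hyp} implies $\delta\|h\|_{L^\infty}\le\frac12$ and
\[
\|u^\sharp\|_{L^\infty}+\|\chi_4U_h^\sharp\|_{w^+}+\delta\|\chi_4U_3^\sharp\|_{w^+}\lesssim\log(2M)\,\|\zeta\|_{Z(w)} .
\]
\end{lemma}

\begin{proof}
The first assertion follows from $\|h\|_{L^\infty}\lesssim\|h\|_w$. For the second we use the isotropic variable $z=T_\delta y$. Functions of $z$ are always regarded as functions of $y$ when their Fourier transforms or weighted norms are taken.

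\textbf{Step 1: a global change of variables.} With $f$ from \eqref{f}, define
\[
E(z)=z+\chi_5(z)\big(\delta he_3+f(z+\delta he_3)\big),\qquad h=h(z_h).
\]
Then $\mathsf F(y)=Le_1+E(T_\delta y)$ on $Q_5$. Each entry of $D_zE-I$ is a sum of products of $\chi_5$, or a first derivative of $\chi_5$, with components of
\[
\delta h,\quad\delta\nabla h,\quad f(\tilde z),\quad\nabla f(\tilde z),\quad\partial_3f(\tilde z)\otimes\delta\nabla h,
\qquad\text{where }\tilde z=\chi_6(z)(z+\delta he_3).
\]
We have $w^+=w$ on the spectrum of $h$. Hence \eqref{product}, \eqref{cutoff} and \eqref{hyp} give $\|\tilde z\|_{w^+,1}\lesssim1$. Expand $f$ and $\nabla f$ in power series on a sufficiently large fixed polydisc. By \eqref{f}, $\|DE-I\|_{w^+,1}$ is as small as we wish once $\iota$ is small and $L$ is large. In particular $E$ is a diffeomorphism of $\R^3$. By another power series, $\|A-I\|_{w^+,1}$ is also as small as we wish, where
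\[
A=\det(DE)\,(DE^TDE)^{-1}.
\]

\textbf{Step 2: the div--curl system.} Let $\alpha=DE^T\,u^\sharp(Le_1+E)\in L^2$. Then
\[
\curl_z\alpha=(T_\delta)_*\zeta,\qquad\divg_z(A\alpha)=0 .
\]
For $y\in Q_5$ we have $\det DE=1$ and $A\alpha=(U_h^\sharp,\delta U_3^\sharp)$. The Helmholtz decomposition gives
\begin{equation}\label{neumann}
\alpha=\alpha^0-\mathcal Q(A-I)\alpha,\qquad\alpha^0=\Kc[(T_\delta)_*\zeta],\quad\mathcal Q=\nabla_z\Delta_z^{-1}\divg_z .
\end{equation}
In the variable $y$, the operator $\mathcal Q$ is still a Fourier multiplier with symbol bounded by one. By Step 1, $\mathcal Q(A-I)$ has norm at most $\frac12$ both in $L^2$ and for $\|\cdot\|_{w^+,1+2}$. Summing the Neumann series in \eqref{neumann}, we obtain
\[
\|\alpha\|_{w^+,1+2}+\|A\alpha\|_{w^+,1+2}\lesssim\|\alpha^0\|_{w^+,1+2}.
\]
The left side controls $\|\alpha\|_{L^\infty}$ and, by \eqref{cutoff}, $\|\chi_4(y)A\alpha\|_{w^+}$. It remains to bound the right side.

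\textbf{Step 3: the flat layer.} Let $d=|(\delta k_h,k_3)|$ and $\mathcal Z=\sum_iw|\hat\zeta_i|/\mu_i$. As a function of $y$, the field $(T_\delta)_*\zeta$ equals $(\zeta_h/\delta,\zeta_3)$. Therefore
\[
|\hat\alpha^0|\le\big(|\hat\zeta_h|+\delta|\hat\zeta_3|\big)/d .
\]
Since $M^{-1}\le\delta\le1$, we have $\br k/\mu\le\max\{1,\delta\br k\}\le1+d$. It follows that
\[
w^+|\hat\alpha^0|\lesssim\mathcal Z+\mathbf 1_{\{|k_3|\le1\}}\,\mathcal Z/d .
\]
The first term is bounded in $L^2(\R^3)$ by $C\|\zeta\|_{Z(w)}$. We bound the second in $L^1_{k_3}L^2_{k_h}$.

For $|k_h|\ge1$ we use $d\gtrsim\delta+|k_3|$ and $\sup_{k_3}\|\mathcal Z(\cdot,k_3)\|_{L^2}\lesssim\|\zeta\|_{Z(w)}$. The latter follows from $\zeta=\chi_2\zeta$ and \eqref{cutoff}.

For $|k_h|,|k_3|\le1$ we have $\mathcal Z\lesssim\|\zeta\|_{L^1}\lesssim\|\zeta\|_{Z(w)}$. Moreover $d\ge|k_3|$ and $d\ge(\delta|k_h||k_3|)^{1/2}$, so
\[
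\|d^{-1}\|_{L^2(|k_h|\le1)}\lesssim\min\big\{|k_3|^{-1},(\delta|k_3|)^{-1/2}\big\}.
\]
In both cases the integral over $|k_3|\le1$ is at most $C\log(2/\delta)\|\zeta\|_{Z(w)}$, and $1/\delta\le M$.
\end{proof}

Lemma \ref{BS} allows the vertical velocity to be of size $\delta^{-1}$. The choice \eqref{h-eq} of $h$ replaces this factor by the multiplier $\mu$.

\begin{lemma}\label{vel}
Assume \eqref{hyp} and put $\mathfrak e=\tau\log(2M)\|\zeta\|_{Z(w)}$. Then
\begin{align*}
\|v\|_{V(w)}&\lesssim\mathfrak e+|\beta|(1+\|h\|_w),\\
\|H\|_w&\lesssim\delta^{-1}\mathfrak e+|\beta|(1+\|h\|_w)(1+\|h\|_w+\|\nabla h\|_w).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{b},
\[
(P^*b)_h=\tfrac23(y_3+h)\Big(1,\frac{y_2}{L+y_1}\Big),\qquad
(P^*b)_3=-\frac{(y_3+h)^2}{3(L+y_1)}-(P^*b)_h\cdot\nabla h .
\]
Hence \eqref{U}, \eqref{product} and Lemma \ref{BS} give
\begin{equation}\label{U-est}
\begin{split}
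\|\chi_4U_h\|_{w^+}&\lesssim\mathfrak e+|\beta|(1+\|h\|_w),\\
\|\chi_4U_3\|_{w^+}&\lesssim\delta^{-1}\mathfrak e+|\beta|(1+\|h\|_w)(1+\|h\|_w+\|\nabla h\|_w).
\end{split}
\end{equation}
The first line bounds $v_h$. The second bounds $H$, by the Cauchy--Schwarz inequality in $k_3$. Since $\delta(1+\|h\|_w+\|\nabla h\|_w)\le2$, it remains to prove
\begin{equation}\label{v3}
\|v_3\|_{w^+/\mu}\lesssim\|\chi_4U_h\|_{w^+}+\delta\|\chi_4U_3\|_{w^+}.
\end{equation}

Let $F=\chi_3U_3$ and $\bar F=\int\psi F\dd y_3$, so that
\[
v_3=\chi_2(1-\Pi_M)F+\chi_2\Pi_M(F-\bar F).
\]
On $\{\br{k_h}>M\}$ we have $1/\mu=1/M\le\delta$, so the first term satisfies \eqref{v3}.

For the second term we use $\divg U=0$. For $|y_3|\le3$ it gives
\[
\partial_3F=\Gamma:=-\divg_h(\chi_3U_h)+\nabla_h\chi_3\cdot U_h .
\]
Consequently
\[
\chi_2\Pi_M(F-\bar F)=\int_{-4}^4\chi_2(y)\psi(y_3-r)\int_0^r(\Pi_M\Gamma)(y_h,y_3-r')\dd r'\dd r .
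\]
Translations are isometries for our norms, and the factors $\chi_2(y)\psi(y_3-r)$ are uniformly bounded multipliers. Also $|k_h|\le\mu(k)$ when $\br{k_h}\le M$. Thus the norm of the second term is at most
$C\|\Pi_M\Gamma\|_{w^+/\mu}\lesssim\|\chi_4U_h\|_{w^+}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\textbf{Part 1: the energy.} The field $\zeta_0$ is the image of $\omega_0$ under an analytic diffeomorphism which depends neither on the path nor on $\eta$. Such maps preserve bounded sets of compactly supported functions of Gevrey order $q$. Hence there is $N=N(q,s,R,\delta_0)\ge1$ with
\[
\big\|e^{\br k^s}\br k^8\hat\zeta_0\big\|_{L^2}\le N/2\qquad\text{for all data in }\mathcal G^q_R .
\]
Fix $T<\infty$. We use the above norms with $M=M_t$, $M_\infty=M_T$ and
\[
\rho(t)=1-\int_0^t\Upsilon(r)\dd r,\qquad\Upsilon(t)=\tfrac\kappa4e^{-\kappa t}.
\]
Put $\eta_0=e^{(2/3+5\kappa)t}$ and $\eta_1=e^{(2-9\kappa)t}$, so that $1\le\eta_0\le\eta_1$. Define
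\[
\Ec=N^{-2}\|\zeta\|_{Z(w_0)}^2+\eta_0^{-2}\|h\|_{w_0}^2+\eta_1^{-2}\|\nabla h\|_{w_0}^2,
\]
and let $\Dc$ be the same expression with $w_*$ in place of $w_0$. The weights grow only polynomially, so $\Ec$ is locally absolutely continuous. Also $\Ec(0)\le\frac14$.

Let $[0,T')$ be the largest subinterval of $[0,T\wedge T_*)$ on which $h$ exists, $\Ec\le1$ and $\supp\zeta\subset Q_2$. By continuity $T'>0$. We show that on this interval
\begin{equation}\label{improve}
\Ec\le\tfrac12,\qquad\supp\zeta\subset Q_{5/4}.
\end{equation}

\textbf{Part 2: the differential inequality.} At a fixed time choose $\theta=(1+\Dc)^{-1/2}$ and $w=w_\theta$. Then
\[
\|\zeta\|_{Z(w)}\le2N,\qquad\|h\|_w\le2\eta_0,\qquad\|\nabla h\|_w\le2\eta_1 .
\]
By \eqref{params}, $2\delta(\eta_0+\eta_1)\le4K\delta_0\le\iota$, so \eqref{hyp} holds. Set
\[
\mathfrak a=\tau N\log(2M)+|\beta|\eta_0,\qquad
\mathfrak b=M\tau N\log(2M)+|\beta|\eta_0\eta_1 .
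\]
Since $w_0\le w$ and $w_*\le w/\theta$, Lemma \ref{vel} yields
\begin{align*}
\|v\|_{V(w_0)}&\lesssim\mathfrak a,&\|v\|_{V(w_*)}&\lesssim\mathfrak a(1+\Dc)^{1/2},\\
\|H\|_{w_0}&\lesssim\mathfrak b,&\|H\|_{w_*}&\lesssim\mathfrak b(1+\Dc)^{1/2}.
\end{align*}
On the spectrum of $H$ we have $|k_h|\le\mu$. Hence, by \eqref{mu},
\[
|\br{\nabla H,\nabla h}_{w_0}|\le M^{1-s}\|H\|_{w_*}\|\nabla h\|_{w_*}.
\]
The functions $\mu,\eta_0,\eta_1$ are nondecreasing in time, so their derivatives contribute nonpositive terms to $\Ec'$. From \eqref{h-eq}, \eqref{zeta-eq} and Lemma \ref{comm} we obtain
\begin{equation}\label{energy}
\Ec'\le-2\Upsilon\Dc+C\mathfrak r\,(1+\Dc),\qquad\|v\|_{L^\infty}\le C\mathfrak r,
\end{equation}
where $C=C(q,s)$ and
\[
\mathfrak r=M^{1-s}\big(\mathfrak a+\mathfrak b/\eta_1\big)+\mathfrak b/\eta_0 .
\]

\textbf{Part 3: choice of $\delta_0$ and $\eta$.} Below, $C_1$ depends only on $q,s,K$, while $C_2$ may also depend on $R$ and $\delta_0$. Neither depends on $\eta$, $\nu$ or $T$. Recall that $2s=\frac23+16\kappa$. By \eqref{G1} and \eqref{params},
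\begin{align*}
M^{1-s}&\le C_1\delta_0^{s-1}e^{(4/3-15\kappa)t},&
\tau N\log(2M)&\le C_2\eta\,e^{-(4/3-3\kappa)t},\\
|\beta|\eta_0&\le C_1\delta_0e^{-(4/3-13\kappa)t},&
M\tau N\log(2M)&\le C_2\eta\,e^{(2/3+4\kappa)t},
\end{align*}
and $|\beta|\eta_1\le C_1\delta_0e^{-\kappa t}$. Therefore
\[
\mathfrak a+\mathfrak b/\eta_1\le(C_1\delta_0+C_2\eta)e^{-(4/3-13\kappa)t},\qquad
\mathfrak b/\eta_0\le(C_1\delta_0+C_2\eta)e^{-\kappa t},
\]
and so
\[
\mathfrak r\le(C_1\delta_0^s+C_2\eta)\,e^{-\kappa t}.
\]
Choose first $\delta_0$ and then $\eta$ so small that $C\mathfrak r\le\Upsilon$. Then \eqref{energy} gives $\Ec'\le\Upsilon$ and $\|v\|_{L^\infty}\le\Upsilon$. Since $\int_0^\infty\Upsilon=\frac14$, this proves \eqref{improve}.

\textbf{Part 4: conclusion.} On $[0,T')$ the function $h$ stays bounded in $L^2$, with $\delta\|h\|_{L^\infty}\le\frac12$. So the solution of \eqref{h-eq} extends beyond $T'$ if $T'<T\wedge T_*$. By \eqref{incone}, \eqref{improve} and continuity, we must have $T'=T\wedge T_*$.

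On this interval $\zeta$ is bounded in $H^7$ and $h$ is bounded in $H^9$. Hence $\omega=(a_tO_t\circ\mathsf F)_*\zeta$ is bounded in $C^1$ and has bounded support. Proposition \ref{local}(1) gives $T_*>T$. As $T$ was arbitrary, the solution is global, and it is smooth by Proposition \ref{local}(2).

Finally, Lemma \ref{BS} and the formula for $\omega$ give, with constants independent of $t$,
\[
\|u_t\|_{L^\infty}\lesssim a_t^{-1}N\log(2M_t)\lesssim(1+t)c_t^{-2/3},\qquad
\|\omega_t\|_{L^\infty}\lesssim a_t^{-2}\delta_t^{-1}N\lesssim c_t^{2/3}.
\]
Returning to the original clock and using Lemma \ref{iwasawa}, we obtain \eqref{rates}. The bounds on $\Pb(\Omega_\nu)$ are those of Lemma \ref{paths}. \qed

\section{Global regularity for H\"older vorticity}\label{sec-holder}

For $p=4$ the noise expands all three directions. The expansion is fast enough to absorb crude estimates of the anisotropy.

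\begin{theorem}\label{holder}
Let $p=4$, $\gamma\in(0,1)$, $R\ge1$ and $0<\epsilon<1$. There exist $\ell,\nu_0>0$ such that the following holds for \eqref{Euler} with the fields $\sigma_k(\cdot+\ell e_1)$. For every $\nu>0$ there is an event of positive probability, and of probability at least $1-\epsilon$ if $\nu\ge\nu_0$, on which the solution is global for every divergence-free $\omega_0$ with
\[
\supp\omega_0\subset B(0,R),\qquad\|\omega_0\|_{C^\gamma}\le R .
\]
On this event, $\limsup_{t\to\infty}t^{-1}\log\|\omega_t\|_{L^\infty}\le-6\nu$.
\end{theorem}

\begin{proof}
Again we translate the data to $B(\ell e_1,R)$. We work on $\Omega_{\nu,\eta}$ with $\kappa=\frac1{12}$, using the clock \eqref{clock}. Constants may depend on $K,R,\gamma$. Put $\delta=c_t^{-2}\le K$, and note that $|n_t|\lesssim1$ by \eqref{G2}. On the ball $\mathsf B=B(\ell e_1,4R)$ with $\ell$ large, \eqref{chart} gives
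\[
\Xi_t:=X_{G_t}\circ\Psi=c_t^4O_t\circ\mathsf F,\qquad\mathsf F=\Psi\circ T_\delta\circ Y_{n_t}.
\]
As $\ell\to\infty$, we have
\[
\Psi(\ell e_1+x)-\ell e_1\to x,\qquad Y_n(\ell e_1+x)-\ell e_1\to x+4nx_3e_1
\]
in $C^\infty_{\rm loc}$, uniformly for bounded $n$. So we can fix $\ell$ such that these maps and their inverses have bounded derivatives of orders one to three on the sets involved. We may also assume that $\Xi_t(\mathsf B)\subset\Cc$ for all $t$, and that $\zeta=(\Xi_t^{-1})_*\omega$ is initially supported in $B(\ell e_1,2R)$, with $\|\zeta_0\|_{C^\gamma}\lesssim1$.

While $\supp\zeta\subset B(\ell e_1,3R)$, Proposition \ref{local}(3) and \eqref{scaling} show that $\zeta$ is transported by
\[
v=\Theta'c_t^{-8}\,\mathsf F^*\Kc[\mathsf F_*\zeta].
\]
The push-forward by $T_\delta$ has norm $O(\delta^{-2})$ on $C^\gamma$, and the pull-back has norm $O(\delta^{-1})$ on $C^{1,\gamma}$. The support of $\mathsf F_*\zeta$ has bounded diameter. The Schauder estimate for $\Kc$ therefore gives
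\[
\|v\|_{C^{1,\gamma}(\mathsf B)}\lesssim\Theta'c_t^{-8}\delta^{-3}\|\zeta\|_{C^\gamma}\lesssim\eta e^{-t}\|\zeta\|_{C^\gamma}.
\]
Let $I(t)=\int_0^t\|v\|_{C^{1,\gamma}(\mathsf B)}\dd r$. Integration along characteristics shows that $\|\zeta_t\|_{C^\gamma}\le Ce^{CI(t)}$, and that the support moves by at most $I(t)$. As long as $I\le1$ we thus have $I\le C\eta$. For $\eta$ small, continuity gives $I\le\frac12$ on $[0,T_*)$.

Proposition \ref{local}(1) now yields $T_*=\infty$. Moreover $\|\omega_t\|_{L^\infty}\lesssim c_t^{-8}\delta^{-1}=c_t^{-6}$. We conclude by Lemmas \ref{iwasawa} and \ref{paths}, with $\nu_0=1/\eta$.
\end{proof}

\appendix

\section{Proof of the commutator estimate}\label{app-comm}

We prove Lemma \ref{comm}. Write $\mathsf w_i=w_0/\mu_i$ and
\[
\mathcal Z=\sum_i\mathsf w_i|\hat\zeta_i|,\qquad\mathcal V=\sum_i\mathsf w_i\frac{\br k}\mu|\hat v_i| .
\]
Since $1\le\mu\le\br k$, the following pointwise bounds hold:
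\begin{gather}
w_0|\hat\zeta|\le\mu\mathcal Z,\qquad w_0|\hat v|\le\mu\mathcal V,\qquad\mathsf w_i\br k|\hat v_i|\le\mu\mathcal V,\label{high}\\
e^{\rho\Lambda}\br k|\hat\zeta|\le\br k^{-6}\mathcal Z,\qquad e^{\rho\Lambda}\br k|\hat v|\le\br k^{-6}\mathcal V.\label{low}
\end{gather}
Decompose
\[
\mathsf w_i(D)(v\cdot\nabla\zeta_i-\zeta\cdot\nabla v_i)=v\cdot\nabla\mathsf w_i(D)\zeta_i+\mathcal R_i .
\]
After an integration by parts, the first term contributes at most $C\|\divg v\|_{L^\infty}\|\zeta\|_{Z(w_0)}^2$, which is acceptable by \eqref{low}. With $j=k-l$, the remainder satisfies
\[
|\hat{\mathcal R}_i(k)|\lesssim\int\Big(|\mathsf w_i(k)-\mathsf w_i(l)|\,|l|\,|\hat v(j)||\hat\zeta_i(l)|+\mathsf w_i(k)\,|j|\,|\hat v_i(j)||\hat\zeta(l)|\Big)\dd l .
\]
We distinguish two cases.
\begin{itemize}
\item If $|j|\ge|l|/2$, then $\mathsf w_i(k)\lesssim\mathsf w_i(j)e^{\rho\Lambda(l)}$. By \eqref{high} and \eqref{low}, the terms containing $\mathsf w_i(k)$ are bounded by $C\mu(j)\mathcal V(j)\br l^{-6}\mathcal Z(l)$. The term containing $\mathsf w_i(l)$ is bounded by $C\br j^{-6}\mathcal V(j)\mathcal Z(l)$.
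\item If $|j|<|l|/2$, then $\mathsf w_i\lesssim\mathsf w_i(l)e^{\rho\Lambda(j)}$ and $|\nabla\log\mathsf w_i|\lesssim\Lambda(l)/\br l$ on the segment from $l$ to $k$. Hence
\[
|\mathsf w_i(k)-\mathsf w_i(l)|\,|l|\lesssim\Lambda(l)\mathsf w_i(l)\,|j|e^{\rho\Lambda(j)} .
\]
The whole integrand is then bounded by $C(\Lambda+\mu)(l)\mathcal Z(l)\br j^{-6}\mathcal V(j)$.
\end{itemize}
Now apply \eqref{mu}. In the first case use $\Lambda(j)\lesssim\Lambda(j)^{1/2}\Lambda(k)^{1/2}\br l$, and in the second use $\Lambda(l)\lesssim\Lambda(k)$. This gives
\[
|\hat{\mathcal R}_i|\lesssim M^{1-s}\Lambda^{1/2}\Big((\Lambda^{1/2}\mathcal V)*(\br\cdot^{-5}\mathcal Z)+(\br\cdot^{-5}\mathcal V)*(\Lambda^{1/2}\mathcal Z)\Big).
\]
Multiply by $\mathcal Z$ and integrate. Since $\br\cdot^{-5}\in L^2(\R^3)$, the lemma follows from the inequalities of Young and Cauchy--Schwarz. \qed

\section{Local well-posedness}\label{app-local}

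We reduce Proposition \ref{local} to the classical particle trajectory method; compare \cite{FL19,BHLT20}. Cut off the $\sigma_k$ smoothly outside $B(0,j)$. The resulting fields generate a stochastic flow $X^j_t$ of smooth diffeomorphisms, equal to the identity outside a compact set \cite[Chapter 4]{Kun90}.

Pair $\omega_t$ with a test one-form carried by $X^j_t$ and apply It\^o's product rule. The stochastic integrals cancel, and the computation can be reversed. Thus, while its support lies in $B(0,j)$, the field $\omega$ solves \eqref{Euler} if and only if
\begin{equation}\label{random}
\varpi=\big((X^j_t)^{-1}\big)_*\omega\quad\text{is transported by}\quad\tilde u=(X^j_t)^*u .
\end{equation}
Since $\tilde u$ is $C^{1,\gamma}$ in space, this means $\varpi_t=(\tilde\Phi_t)_*\omega_0$, where $\tilde\Phi$ is the flow of $\tilde u$. Equivalently,
\[
\partial_t\tilde\Phi=DX^j_t(\tilde\Phi)^{-1}\,\mathcal F(X^j_t\circ\tilde\Phi),\qquad\tilde\Phi_0=\mathrm{id},
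\]
with
\[
\mathcal F(\Phi)(x)=\frac1{4\pi}\int D\Phi(y)\omega_0(y)\times\frac{\Phi(x)-\Phi(y)}{|\Phi(x)-\Phi(y)|^3}\dd y .
\]
Consider the norm $|\Phi(0)|+\|D\Phi\|_{C^\gamma}$. For $\omega_0\in C_c^\gamma$, the map $\mathcal F$ is bounded and locally Lipschitz on bounded sets where $\det D\Phi$ has a positive lower bound \cite[Section 4.1]{MB02}. Picard iteration therefore gives a unique local solution, which is adapted and is constructed pathwise from $X^j$. We put $\Phi_t=X^j_t\circ\tilde\Phi_t$.

The solution continues as long as $\|\omega\|_{C^\gamma}$ is bounded and the support stays in $B(0,j)$. Indeed, $\tilde u$ is then bounded in $C^{1,\gamma}$, which controls $\tilde\Phi$ and its Jacobian. On bounded time intervals, the Schauder estimates give $\|\tilde u\|_{C^{r+1,\gamma}}\lesssim\|\varpi\|_{C^{r,\gamma}}$ for every integer $r\ge0$. Higher regularity then propagates in \eqref{random} by the usual linear Gr\"onwall argument. By uniqueness the solutions for different $j$ agree. Letting $j\to\infty$ gives the maximal solution, together with (1) and (2).

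For (3), observe that $X^j_t\circ(X^j_r)^{-1}$ and $X_{G_tG_r^{-1}}$ solve the same stochastic differential equation until the trajectory leaves $\Cc\cap B(0,j)$. Almost surely they agree up to this exit time, for all rational $r$ and all starting points. So, locally in time and near the support of $\omega$, the maps $(X^j_t)^{-1}$ and $X_{G_t}^{-1}$ differ by a time-independent diffeomorphism. Hence (3) follows from \eqref{random}. \qed

\end{document}
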